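\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\dtop}{\partial_{\rm top}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Gram}{Gram}

\begin{document}

\title{On the triangulability of topological manifolds with upper curvature bounds}
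\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a topological manifold which carries a metric with curvature bounded above, in the sense of Alexandrov, is homeomorphic to a simplicial complex. This is the converse of a theorem of Berestovskii, and in dimension $4$ it says that the manifold is smoothable. The proof cuts the space into cells whose intrinsic and topological boundaries agree. As a consequence, in every dimension $n\ge 6$ there is a closed aspherical manifold with hyperbolic fundamental group that has no locally $\CAT(0)$ metric.
\end{abstract}

\section{Introduction}

The topology of manifolds with a synthetic upper curvature bound has been studied both through examples and through structure theory. When we say manifold, we mean a second countable topological manifold without boundary, and a metric on it is always required to induce its topology. Berestovskii \cite{Ber83} proved that every finite dimensional polyhedron carries a $\CAT(1)$ metric. Davis and Januszkiewicz \cite{DJ91} found closed locally $\CAT(0)$ manifolds of dimension $n\ge5$ without a PL structure. With Lafont \cite{DJL12} they found smooth locally $\CAT(0)$ $4$-manifolds without a Riemannian metric of nonpositive curvature. All these examples are polyhedral. For general metrics, Lytchak and Nagano \cite{LN22} answered a question of Alexandrov by characterizing the manifolds among locally compact spaces with curvature bounded above. Lytchak, Nagano and Stadler \cite{LNS24} then proved that a $\CAT(0)$ $4$-manifold is homeomorphic to $\R^4$.

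These results leave open which manifolds carry such a metric. Berestovskii's theorem covers the triangulable ones, but non-triangulable manifolds exist in dimension $4$, by the work of Freedman \cite{Fre82} and Casson, and in all higher dimensions, by the work of Manolescu \cite{Man16}. Two questions remain:
\begin{enumerate}
\item is a $4$-manifold with curvature bounded above smoothable?
\item is a manifold of dimension $n\ge5$ with curvature bounded above triangulable?
\end{enumerate}
To our knowledge both were open even for closed locally $\CAT(0)$ manifolds, and no manifold was known to admit no upper curvature bound at all. We answer both questions.

\begin{theorem}\label{thm:main1}
For an $n$-dimensional manifold $X$ the following are equivalent:
\begin{enumerate}
\item $X$ admits a metric with curvature bounded above;
\item $X$ is homeomorphic to a locally finite simplicial complex.
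\end{enumerate}
If $n=4$, they hold if and only if $X$ admits a smooth structure.
\end{theorem}

Theorem \ref{thm:main1} will be deduced from a decomposition theorem. It holds for all finite dimensional GCBA spaces, that is, locally compact, locally geodesically complete spaces with curvature bounded above. Below, $\Sigma_xX$ is the space of directions, $\dtop$ is the topological boundary, $\Lk$ is the link, $*$ is the join, and $\Sph^{-1}=\varnothing$.

\begin{theorem}\label{thm:main2}
Let $X$ be a finite dimensional GCBA space. Every open cover of $X$ is refined by a locally finite cover $\{V_a\}$ by compact sets, with finite dimensional nerve $N$, such that
\begin{enumerate}
\item\label{main2:AR} every nonempty intersection of the sets $V_a$ is an absolute retract;
\item\label{main2:bd} $\dtop V_a=\bigcup_{b\ne a}V_a\cap V_b$ for every $a$;
\item\label{main2:link} for every $d$-simplex $\sigma$ of $N$ there is $x\in X$ such that $\Sph^{d-1}*\Lk(\sigma)$ is homotopy equivalent to $\Sigma_xX$.
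\end{enumerate}
\end{theorem}

A cover by small closed balls already satisfies item \ref{main2:AR}, so its nerve has the homotopy type of $X$. The content of the theorem is item \ref{main2:link}, which controls the \emph{local} homotopy type of the nerve. When $X$ is a manifold, it forces $N$ to be a manifold too.

\begin{remark}
For $n\ge5$ one cannot ask for a PL structure in Theorem \ref{thm:main1}, because of the examples in \cite{DJ91}. The assumption that $X$ is a manifold cannot be dropped either. Kleiner observed that there are $2$-dimensional GCBA spaces which are not polyhedra, see the discussion in \cite{LN19}. In particular the complex $N$ in Theorem \ref{thm:main2} need not be homeomorphic to $X$.
\end{remark}

A related idea appears in Kapovitch and Zhu \cite{KZ22}. Under lower curvature bounds, they identify the intrinsic boundary of a subspace of full dimension with its topological boundary. They do so by passing to cones, where blow-ups produce Euclidean factors, and applying an open mapping theorem. Their theorems do not apply to upper bounds, but we make a similar comparison for each intersection $V_\sigma=\bigcap_{a\in\sigma}V_a$. Its intrinsic boundary is the union of its proper faces, and has the homotopy type of $\Lk(\sigma)$. Its extrinsic boundary is its topological boundary in a level set of codimension $d$, and becomes a cross section of a cone after blow-up. Item \ref{main2:link} results from the agreement of the two.

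Two difficulties have to be overcome. First, a GCBA space need not be locally homeomorphic to its tangent cones, so we do not know the homeomorphism type of $V_\sigma$. We therefore transfer only homotopy types from the cones, as Lytchak and Nagano do for fibers of strainer maps \cite{LN19}. A homeomorphism is produced only at the very end, by controlled topology, as in \cite{GPW90}, \cite[Section 3]{Kap07} and \cite{LN22}. Second, the scale below which a point looks conical has no positive lower bound, even on a compact set. We cover $X$ by generations of balls of rapidly decreasing size, each centered at a point which is conical at the scale of that ball. Seen from one center, nearby centers of the same generation lie in the Euclidean factor of the cone, and older spheres look like hyperplanes. This is a form of the cone splitting principle, compare \cite{CN13}. Within a generation we use the power diagram of a union of balls \cite{Ede95}, and we reach general position by choosing one radius at a time, as in \cite{CDEFT00}.

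A motivation for Theorem \ref{thm:main1} is Gromov's question whether every hyperbolic group is $\CAT(0)$. For the fundamental group of a closed aspherical manifold, one might hope to find the required metric on the manifold itself. Corollary \ref{cor:asph} shows that this can fail in every dimension $n\ge6$.

Section \ref{sec:prelim} collects the geometric and topological results that we quote. In section \ref{sec:blow} we study blow-ups and prove an open mapping lemma, which is used in section \ref{sec:equi} to compare the two boundaries. Section \ref{sec:cells} contains the construction of the cells and the proofs of Theorem \ref{thm:main2} and Theorem \ref{thm:main1}. Applications are given in section \ref{sec:app}.

\section{Preliminary}\label{sec:prelim}

\subsection{Structure theory of GCBA spaces}

A metric space $(X,\dist)$ has \emph{curvature bounded above} if, for some $\kappa$, every point has a $\CAT(\kappa)$ neighborhood. We may take $\kappa>0$. Such a space is \emph{GCBA} if it is separable, locally compact, has no isolated points, and every local geodesic extends beyond its endpoints. A manifold of positive dimension with curvature bounded above is GCBA \cite[Proposition II.5.12]{BH99}. We write $\dist_x=\dist(x,\cdot)$, and dimension means covering dimension.

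Call a closed ball $\bar B_R(x)$ \emph{small} if $100R\le\pi/\sqrt\kappa$ and $\bar B_{10R}(x)$ is compact and $\CAT(\kappa)$. We use the following basic facts about a GCBA space, see \cite[Sections 3--5]{LN19}.
\begin{enumerate}
\item In a small ball, geodesics are unique, depend continuously on their endpoints, and extend in both directions up to the boundary sphere. Distance functions from its points are convex on it and satisfy the first variation formula.
\item For every compact $Q\subseteq X$ there are $R,D>0$ such that $\bar B_R(x)$ is small and $D$-doubling for all $x\in Q$.
\item The space $\Sigma_xX$ is compact and $\CAT(1)$, and the tangent cone $T_xX$ is the Euclidean cone over it. The map $\log_x$ sends a small ball $\bar B_R(x)$ onto the $R$-ball around the vertex of $T_xX$. As $R\to0$, it changes distances in this ball by $o(R)$.
\end{enumerate}
Consequently, if $x_i\in Q$ and $r_i\to0$, then a subsequence of $(X,\dist/r_i,x_i)$ converges to a proper, doubling, geodesically complete $\CAT(0)$ space.

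A function is \emph{affine} if it is affine along every geodesic.

\begin{theorem}[\cite{AB05,LS07}]\label{thm:split}
A proper geodesically complete $\CAT(0)$ space with a non-constant continuous affine function splits isometrically as $\R\times Y$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{LN22}}]\label{thm:LN}
If $X$ is an $n$-manifold with curvature bounded above, then every $\Sigma_xX$ is homotopy equivalent to $\Sph^{n-1}$.
\end{theorem}

\subsection{Local contractibility and nerves}

A compact, finite dimensional, contractible and locally contractible metric space is an absolute retract (AR in short). A family of metric spaces is \emph{uniformly locally contractible} if for every $\eps>0$ there is $\delta>0$ such that each $\delta$-ball in each member contracts inside the concentric $\eps$-ball.

\begin{theorem}[\cite{Pet90}]\label{thm:petersen}
Let $A_i\to A$ be a Gromov--Hausdorff convergent sequence of compact metric spaces. If $A$ and the $A_i$ are uniformly locally contractible and have uniformly bounded dimension, then $A_i$ is homotopy equivalent to $A$ for large $i$.
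\end{theorem}

Let $\alpha$ be an open cover of $X$. A proper map $f:N\to X$ is an \emph{$\alpha$-equivalence} if it has a homotopy inverse $g$ with the following control: each track of the homotopy $fg\simeq{\rm id}_X$, and the $f$-image of each track of $gf\simeq{\rm id}_N$, lies in a member of $\alpha$. We need Borsuk's nerve theorem \cite{Bor48} in controlled form, so we recall its proof.

\begin{lemma}\label{lem:nerve}
Let $\{V_a\}$ be a locally finite cover of a metric space $X$ by compact sets, with finite dimensional nerve $N$. Suppose that all nonempty intersections are ARs. Then there is a homotopy equivalence $N\to X$ which is an $\alpha$-equivalence whenever $\{V_a\}$ refines $\alpha$.
\end{lemma}

\begin{proof}
Let $D_a$ be the closed star of the vertex $a$ in the barycentric subdivision of $N$. The cover $\{D_a\}$ has nerve $N$, and its nonempty intersections $D_\sigma$ are finite cones, hence ARs. Construct $f:N\to X$ with $f(D_\sigma)\subseteq V_\sigma$ by downward induction on $\dim\sigma$. At each step $f$ is already defined on the closed subset $\bigcup_{\tau\supsetneq\sigma}D_\tau$ of $D_\sigma$, and it extends because $V_\sigma$ is an AR. In the same way construct $g:X\to N$ with $g(V_\sigma)\subseteq D_\sigma$. The same induction on $V_\sigma\times[0,1]$ and $D_\sigma\times[0,1]$ gives homotopies $fg\simeq{\rm id}$ and $gf\simeq{\rm id}$ preserving every $V_a$ and every $D_a$, respectively. By local finiteness all these maps are continuous and proper.
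\end{proof}

\subsection{Recognition of manifolds}

A locally finite simplicial complex is a \emph{polyhedral homology $n$-manifold} if the link of every $d$-simplex has the integral homology of $\Sph^{n-d-1}$.

\begin{theorem}\label{thm:edwards}
Let $N$ be a polyhedral homology $n$-manifold, $n\ge4$, with simply connected vertex links. Then $N$ is a topological manifold. If $n=4$, it is a PL manifold and hence smoothable.
\end{theorem}

For $n\ge5$ this is due to Edwards and Cannon \cite{Edw80,Can79}. For $n=4$ the vertex links are closed $3$-manifolds, so they are spheres by Perelman's solution of the Poincar\'e conjecture, see \cite{MT07}.

\begin{theorem}[$\alpha$-approximation]\label{thm:alpha}
Let $X$ be an $n$-manifold, where either $n\ge5$, or $n=4$ and $X$ is closed. There is an open cover $\alpha$ of $X$ such that every $n$-manifold admitting an $\alpha$-equivalence to $X$ is homeomorphic to $X$.
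\end{theorem}

For $n\ge5$ this was proved by Chapman and Ferry \cite{CF79}. The case $n=4$ rests on Quinn's work \cite{Qui82}, see \cite{FW91}.

\section{Blow-ups and open mapping for GCBA spaces}\label{sec:blow}

In sections \ref{sec:blow}--\ref{sec:cells}, $X$ is a GCBA space of dimension $n<\infty$.

\begin{definition}
Let $0<\eps\le1/100$. A point $x$ is \emph{$\eps$-conical at scale $r$} if $r\le\eps^2$, the ball $\bar B_{r/\eps}(x)$ is small, and $\log_x$ changes distances in this ball by at most $\eps r$.
\end{definition}

The condition gets stronger as $\eps$ decreases. For fixed $\eps$, every point is $\eps$-conical at all sufficiently small scales.

\subsection{The limit cone}\label{subsec:cone}

Suppose that the points $x_i$ lie in a compact set and are $\eps_i$-conical at scale $r_i$, where $\eps_i\to0$. Put $X_i=(X,\dist/r_i)$. The spaces $\Sigma_{x_i}X$ are uniformly doubling, so after passing to a subsequence they converge to a compact $\CAT(1)$ space $\Sigma$. Then $(X_i,x_i)$ converges to $(T,o)$, where $T$ is the Euclidean cone over $\Sigma$ and $o$ is its vertex. Balls of radius less than $\pi/2$ in a $\CAT(1)$ space are contractible, so Theorem \ref{thm:petersen} gives
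\begin{equation}\label{eq:link}
\Sigma_{x_i}X\simeq\Sigma\qquad\text{for large }i.
\end{equation}

Write $T=\R^k\times C$ with $k$ maximal, denote its points by $w=(v,z)$, and let $o=(0,o_C)$. Since $v$ is linear along rays from $o$, the factor $C$ is a cone with vertex $o_C$, possibly a single point. We identify $\R^k$ with $\R^k\times\{o_C\}$ and write $|\cdot|$ for the distance to the vertex. By Theorem \ref{thm:split}, a continuous affine function on $T$ is constant on each $\{v\}\times C$, so it is an affine function of $v$.

A \emph{quadric} on $T$ is a function of the form
\[
g(w)=\lambda|w|^2+\langle u,v\rangle+\mu,\qquad \lambda,\mu\in\R,\ u\in\R^k.
\]
Along a unit speed geodesic in a Euclidean cone, $|w(t)|^2-t^2$ is affine. Hence quadrics are differentiable along all geodesics.

A quadric is the pullback, under $w\mapsto(v,|z|)$, of the function on $\R^k\times\R$ given by the same formula. We define $\nabla g(w)=(2\lambda v+u,2\lambda|z|)$ to be the gradient of that function. Put $H_w=\R^k\times\{tz:t\ge0\}$. This is a flat convex subset of $T$, which is a half space if $z\ne o_C$ and equals $\R^k$ otherwise. In both cases $w$ lies in its relative interior, and $\nabla g(w)$ is the usual gradient of $g|_{H_w}$.

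\begin{definition}
A sequence of functions $g_i$, defined on balls around $x_i$ in $X_i$ with radii tending to infinity, is \emph{admissible} if $g_i=g_i'-g_i''$, where $g_i'$ and $g_i''$ are continuous and convex and converge to quadrics uniformly on bounded sets.
\end{definition}

\begin{lemma}\label{lem:C1}
Let $g_i\to g$ be admissible. Then the $g_i$ are uniformly Lipschitz on bounded sets. If unit speed geodesics $\gamma_i:[-1,1]\to X_i$ converge to $\gamma$ and $t_i\to0$, then both one-sided derivatives of $g_i\circ\gamma_i$ at $t_i$ converge to $(g\circ\gamma)'(0)$.
\end{lemma}

\begin{proof}
We may assume that $g_i$ is convex. Its one-sided derivatives along a geodesic lie between the backward and forward difference quotients of any step $s>0$. Since geodesics extend, taking $s=1$ gives the first claim. For the second, let $i\to\infty$ and then $s\to0$.
\end{proof}

\subsection{Open mapping}

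The next lemma plays the part that invariance of domain plays in \cite{KZ22}. It is proved by the successive approximation used for strainer maps in \cite{BGP92,LN19}.

\begin{lemma}\label{lem:lift}
Let $F_i\to F$ be maps to $\R^m$ with admissible components. Suppose that the gradients of the components of $F$ are linearly independent at $w\in T$, and let $w_i\to w$. Then there are $\delta,L>0$ and, for large $i$, continuous maps $\Phi_i:B_\delta(w_i)\times B_\delta(F(w))\to X_i$ such that
\begin{equation}\label{eq:lift}
F_i(\Phi_i(y,t))=t,\qquad \dist_{X_i}(y,\Phi_i(y,t))\le L|F_i(y)-t|.
\end{equation}
\end{lemma}

\begin{proof}
Choose vectors $\xi_1,\dots,\xi_m$ tangent to $H_w$ with $d_wF(\xi_l)=e_l$, the standard basis of $\R^m$. Fix $s>0$ so small that $q_l^\pm=w\pm s\xi_l\in H_w$, and choose $q_{l,i}^\pm\to q_l^\pm$. For $y$ near $w_i$ and small $\tau\in\R$, let $P_l(y,\tau)$ be the point at distance $|\tau||\xi_l|$ from $y$ on the geodesic to $q_{l,i}^\pm$, the sign being that of $\tau$. This is continuous in $(y,\tau)$.

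We claim that there is $\delta'>0$ such that, for large $i$,
\begin{equation}\label{eq:move}
|F_i(P_l(y,\tau))-F_i(y)-\tau e_l|\le\frac{|\tau|}{2m}
\end{equation}
whenever the motion stays in $B_{\delta'}(w_i)$. Indeed, take any $y_i\to w$ and extend the geodesic from $y_i$ to $q_{l,i}^\pm$ in both directions. Every limit of these geodesics contains the segment from $w$ to $q_l^\pm$. By Lemma \ref{lem:C1}, the derivative of $F_i$ at $y_i$ towards $q_{l,i}^\pm$ tends to $\pm e_l/|\xi_l|$. The same holds along any subsequence. So this derivative is as close as we wish to $\pm e_l/|\xi_l|$ throughout $B_{\delta'}(w_i)$, if $\delta'$ is small and $i$ is large. Integration gives \eqref{eq:move}.

Given $(y,t)$, put $(\tau_1,\dots,\tau_m)=t-F_i(y)$ and apply $P_1(\cdot,\tau_1),\dots,P_m(\cdot,\tau_m)$ in turn. With $L=2\sum_l|\xi_l|$, the resulting point $P(y,t)$ satisfies
\[
|F_i(P(y,t))-t|\le\tfrac12|F_i(y)-t|,\qquad \dist_{X_i}(y,P(y,t))\le\tfrac L2|F_i(y)-t|.
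\]
If $\delta$ is small and $i$ is large, all iterates of $P(\cdot,t)$ stay in $B_{\delta'}(w_i)$ and converge uniformly in $(y,t)$. Their limit is $\Phi_i$.
\end{proof}

\begin{remark}\label{rmk:dim}
It follows that $k\le n$. Indeed, the coordinates $\langle e_l,v\rangle=\frac12(\dist_o^2-\dist_{e_l}^2+1)$ are limits of admissible sequences. For the map with these components, $\Phi_i(w_i,\cdot)$ is a continuous injection of a $k$-dimensional ball into $X$.
\end{remark}

\subsection{Configurations of balls}

By a \emph{ball} $a$ we mean a triple consisting of a center $x_a$, a scale $r_a>0$ and a radius $\rho_a\in[r_a,2r_a]$. We attach to it the function
\[
f_a=\frac{\dist_{x_a}^2-\rho_a^2}{r_a}.
\]
For $y$ lying in small balls around $x_a$ and $x_b$ we define
\begin{equation}\label{eq:pairing}
\langle\nabla f_a,\nabla f_b\rangle_y=\frac{4\,\dist(y,x_a)\,\dist(y,x_b)\cos\angle x_ayx_b}{r_ar_b},
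\end{equation}
which is zero if $y$ is one of the two centers. This pairing is extended bilinearly to formal linear combinations of the $f_a$. For a list $\mathcal F$ of such combinations, $\Gram_y\mathcal F$ is the determinant of the matrix of their pairings. It equals $1$ for the empty list.

\begin{definition}
A ball $a$ is a \emph{neighbor} of a ball $c$ if either
\[
r_a=r_c\ \text{ and }\ \dist(x_a,x_c)\le6r_c,\qquad\text{or}\qquad r_a>r_c\ \text{ and }\ |\dist(x_a,x_c)-\rho_a|\le4r_c.
\]
An \emph{$\eps$-configuration at $c$} is a finite set of neighbors of $c$, containing $c$, in which every center $x_a$ is $\eps$-conical at scale $r_a$, and every scale satisfies $r_a=r_c$ or $r_a\ge r_c/\eps$.
\end{definition}

Neither notion depends on the radius $\rho_c$.

\begin{lemma}\label{lem:config}
Consider $\eps_i$-configurations of bounded cardinality at balls with center $x_i$ and scale $r_i$, where $x_i,r_i,\eps_i$ are as in section \ref{subsec:cone}. After passing to a subsequence, their members can be labeled by a fixed set so that each $f_a/r_i$ is an admissible sequence, and its limit $\hat f_a$ has the following properties.
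\begin{enumerate}
\item\label{config:same} If $r_a=r_i$, then $x_a$ converges to a point $v_a\in\R^k$ with $|v_a|\le6$, and $\hat f_a=\dist_{v_a}^2-\rho^2$ for some $\rho\in[1,2]$.
\item\label{config:old} If $r_a>r_i$, then $\hat f_a$ is affine, $|\nabla\hat f_a|\le4$ and $|\hat f_a(o)|\le16$.
\item\label{config:gram} If $y_i\to w$, then $\langle\nabla f_a,\nabla f_b\rangle_{y_i}\to\langle\nabla\hat f_a(w),\nabla\hat f_b(w)\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $f_a/r_i$ are convex, and on bounded subsets of $X_i$ they are uniformly bounded and uniformly Lipschitz. So we may assume that they converge, that the ratios $\rho_a/r_a$ converge, and that each label falls in the same case for all $i$.

In case \ref{config:same}, let $p$ be the limit of $x_a$. Since $x_a$ is $\eps_i$-conical at scale $r_i$, the space $T$ is also a cone with vertex $p$. Thus $\dist_p^2-\dist_o^2$ is affine, hence a function of $v$ alone. The minimum of $\dist_p^2$ is therefore attained where $z=o_C$, which means that $p\in\R^k$.

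In case \ref{config:old}, we also blow up at $x_a$ at the larger scale $r_a$. There $f_a/r_a$ converges to the squared distance from the vertex minus a constant. Let $\gamma_i$ be unit speed geodesics of $X$, of length $O(r_i)$ and within distance $O(r_i)$ of $x_i$. Extend them by $r_a$ in both directions and apply Lemma \ref{lem:C1} to this second blow-up. As $r_i/r_a\to0$, the oscillation of $(f_a\circ\gamma_i)'$ on the original segment tends to zero. Every geodesic of $T$ is a limit of such segments, so $\hat f_a$ is affine. It is Lipschitz with constant $\ell=\lim2\rho_a/r_a\le4$, and it decreases at rate $\ell$ along every limit of geodesics directed to $x_a$. Hence $|\nabla\hat f_a|=\ell$, and these limit geodesics have direction $-\nabla\hat f_a$. The bound on $\hat f_a(o)$ comes from the definition of a neighbor.

For item \ref{config:gram}, the first variation formula shows that \eqref{eq:pairing} at $y_i$ equals $-2\dist(y_i,x_b)/r_b$ times the derivative of $f_a$ at $y_i$ towards $x_b$. In both cases $2\dist(y_i,x_b)/r_b\to|\nabla\hat f_b(w)|$. If this limit is zero we are done. Otherwise the geodesics towards $x_b$ converge to a geodesic leaving $w$ inside $H_w$ in the direction $-\nabla\hat f_b(w)$, and Lemma \ref{lem:C1} applies to their extensions.
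\end{proof}

By a quadric on $\R^{n+1}$ we mean a function $\lambda|w|^2+\langle u,w\rangle+\mu$. Its \emph{size} is $\max(|\lambda|,|u|,|\mu|)$.

\begin{corollary}\label{cor:model}
Given a compact $Q\subseteq X$, an integer $M$ and $\delta>0$, there is $\eps>0$ such that every $\eps$-configuration at a ball $c$ with $x_c\in Q$ has the following properties, where $r=r_c$.
\begin{enumerate}
\item\label{model:count} If the centers of its members of scale $r$ are at mutual distances at least $r$, then there are at most $13^n$ of them.
\item\label{model:approx} If it has at most $M$ members, then there are quadrics $\hat f_a$ on $\R^{n+1}$ of size at most $50$, and for each $y\in\bar B_{3r}(x_c)$ there is $\hat y\in\R^{n+1}$ with $|\hat y|\le4$, such that for all members $a,b$
\[
|f_a(y)/r-\hat f_a(\hat y)|\le\delta,\qquad |\langle\nabla f_a,\nabla f_b\rangle_y-\langle\nabla\hat f_a(\hat y),\nabla\hat f_b(\hat y)\rangle|\le\delta.
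\]
\end{enumerate}
\end{corollary}

\begin{proof}
Argue by contradiction and apply Lemma \ref{lem:config}. If item \ref{model:count} failed, we would obtain $13^n+1$ points at mutual distances at least $1$ in a closed ball of radius $6$ in $\R^k$. Since $k\le n$, comparing volumes rules this out. For item \ref{model:approx}, compose a Gromov--Hausdorff approximation $X_i\to T$ with the map $(v,z)\mapsto(v,|z|)\in\R^{k+1}\subseteq\R^{n+1}$. The convergence in Lemma \ref{lem:config} holds along every convergent sequence of points, so it is uniform on bounded sets.
\end{proof}

\section{Equivalence of the two boundaries of a cell}\label{sec:equi}

We remain in the setting of section \ref{subsec:cone}. Let $g_i^1,\dots,g_i^d$ and $h_i^1,\dots,h_i^q$ be admissible sequences with affine limits, and let $h_i^0=\dist_{X_i}(x_i,\cdot)^2-\rho_i^2$, where $\rho_i\to\rho\in[1,2]$. Put
\begin{align*}
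Z_i&=\{g_i^1=\dots=g_i^d=0\},\\
W_i&=Z_i\cap\{\textstyle\max_{0\le l\le q}h_i^l\le0\},\\
\partial W_i&=Z_i\cap\{\textstyle\max_{0\le l\le q}h_i^l=0\}.
\end{align*}
Thus $\partial W_i$ is the union of the faces of $W_i$. Define $Z,W,\partial W\subseteq T$ in the same way from the limit functions $g^l,h^l$.

\begin{proposition}\label{prop:cell}
Suppose that the $W_i$ are nonempty. Suppose also that at each point of $W$, those of the functions $g^l,h^l$ that vanish there have linearly independent gradients. Then for large $i$
\begin{enumerate}
\item\label{cell:bd} $\partial W_i$ is the topological boundary of $W_i$ in $Z_i$;
\item\label{cell:AR} $W_i$ is an AR;
\item\label{cell:link} $\Sph^{d-1}*\partial W_i\simeq\Sigma_{x_i}X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Limits of points of $W_i$ lie in $W$, and limits of points of $\partial W_i$ lie in $\partial W$. In particular $W\ne\varnothing$.

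{\bf Step 1:} We describe the two boundaries in the cone.

The $g^l$ are independent affine functions of $v$, so $Z=E\times C$ for an affine subspace $E\subseteq\R^k$ of codimension $d$. Take $w\in W$ and apply the implicit function theorem in $H_w$. It gives a nearby point $(v_0,z_0)\in Z$ at which all $h^l$ are negative. They are then negative at $w_0=(v_0,o_C)$ as well.

The space $Z$ is a Euclidean cone with vertex $w_0$ over a compact $\CAT(1)$ space $\Lambda$, which is empty if $Z$ is a point. Since $(T,o)$ is isometric to $(\R^d\times Z,(0,w_0))$, we have $\Sigma\cong\Sph^{d-1}*\Lambda$. On every ray of $Z$ from $w_0$, the function $\max_lh^l$ is convex, starts negative and tends to infinity. So it vanishes exactly once, and changes sign there. Hence $\partial W$ is the topological boundary of $W$ in $Z$, and radial projection $\partial W\to\Lambda$ is a continuous bijection of compact spaces. We conclude that
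\begin{equation}\label{eq:model}
\Sph^{d-1}*\partial W\cong\Sigma.
\end{equation}
Moreover $W$ is convex, hence contractible, and both $W$ and $\partial W\cong\Lambda$ are locally contractible.

{\bf Step 2:} We prove item \ref{cell:bd}, and show that $W_i\to W$ and $\partial W_i\to\partial W$.

Fix $w\in W$ and $w_i\to w$. Let $F_i$ consist of all $g_i^l$ and of those $h_i^l$ with $h^l(w)=0$, and let $p$ be the number of the latter. The other $h_i^l$ are negative on a ball of fixed radius around $w_i$. In this ball
\[
W_i=F_i^{-1}(\Gamma),\qquad\partial W_i=F_i^{-1}(\partial\Gamma),\qquad\text{where }\Gamma=\{0\}^d\times(-\infty,0]^p
\]
and $\partial\Gamma$ is the boundary of $\Gamma$ in $\{0\}^d\times\R^p$. Let $\Phi_i$ be given by Lemma \ref{lem:lift}; if $d=p=0$, it is just the projection to the first factor. From now on we work in a ball around $w_i$ of sufficiently small fixed radius. By compactness of $W$, finitely many such balls cover $W_i$ for large $i$.

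The points $\Phi_i(w_i,0)$ converge to $w$. They lie in $W_i$, and in $\partial W_i$ if $w\in\partial W$. This proves the two convergences, with the understanding that $\partial W_i=\varnothing$ for large $i$ if $\partial W=\varnothing$.

Points of $W_i\setminus\partial W_i$ are interior to $W_i$ in $Z_i$. If $y\in\partial W_i$, let $t\to F_i(y)$ within $(\{0\}^d\times\R^p)\setminus\Gamma$. Then $\Phi_i(y,t)\in Z_i\setminus W_i$ tends to $y$ by \eqref{eq:lift}. This proves item \ref{cell:bd}.

{\bf Step 3:} We show that the $W_i$ and $\partial W_i$ are uniformly locally contractible, and conclude.

Let $\Gamma'$ be $\Gamma$ or, when $p\ge1$, $\partial\Gamma$. The first set is convex and the second is bi-Lipschitz to $\R^{p-1}$. So any $t,t'\in\Gamma'$ are joined in $\Gamma'$ by a path $c_{t,t'}$ which depends continuously on $(t,t')$ and has diameter at most a constant times $|t-t'|$. For $y,y'\in F_i^{-1}(\Gamma')$ near $w_i$, let $\gamma_{y,y'}:[0,1]\to X_i$ be the geodesic between them, and consider
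\[
s\longmapsto\Phi_i\bigl(\gamma_{y,y'}(s),\,c_{F_i(y),F_i(y')}(s)\bigr).
\]
By \eqref{eq:lift} this path joins $y$ to $y'$ in $F_i^{-1}(\Gamma')$, and it depends continuously on $y$. Since the $F_i$ are uniformly Lipschitz, its diameter is at most $L'\dist_{X_i}(y,y')$, with $L'$ independent of $i$. Fixing $y'$, we obtain the required contractions of balls around $y'$.

Theorem \ref{thm:petersen} now gives $W_i\simeq W$ and $\partial W_i\simeq\partial W$ for large $i$. So $W_i$ is compact, finite dimensional, contractible and locally contractible, which proves item \ref{cell:AR}. Item \ref{cell:link} follows from \eqref{eq:model} and \eqref{eq:link}.
\end{proof}

\section{Cell decomposition and triangulation}\label{sec:cells}

\subsection{General position}

We need transversality with constants that do not deteriorate from one generation of balls to the next. They come from an elementary form of Sard's theorem.

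\begin{lemma}\label{lem:sard}
Given $n$, $M$ and $\eta,\beta>0$, the following holds for all sufficiently small $\eta'>0$. Let $g_1,\dots,g_m,g$ be quadrics on $\R^{n+1}$ of size at most $100$, with $0\le m\le M$. Consider the points $w$ with $|w|\le4$ at which
\[
|g_l(w)|\le2\eta'\ \text{ for all }l,\qquad\Gram_w(g_1,\dots,g_m)\ge\eta/2,\qquad\Gram_w(g_1,\dots,g_m,g)\le2\eta'.
\]
The values of $g$ at these points are contained in two intervals of length $\beta$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\eta'\to0$, constant $m$ and convergent coefficients, and use the same letters for the limit quadrics. Every limit of the values in question is a critical value of $g$ on $Y=\{g_1=\dots=g_m=0\}$, attained at a point where the $\nabla g_l$ are independent. It suffices to show that there are at most two such critical values.

After taking linear combinations, at most one of the $g_l$ is not affine. So if $Y$ contains a point where the $\nabla g_l$ are independent, then $Y$ is an affine subspace or a round sphere, of codimension $m$. On an affine subspace $g$ has at most one critical value. On a round sphere it agrees with an affine function, and has at most two.
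\end{proof}

We now fix constants depending only on $n$. Put
\[
M=13^n+n+1,\qquad\beta=2^{-M-3},\qquad\eta_0=1.
\]
For $1\le m\le M$, choose $0<\eta_m\le\min(\eta_{m-1},\beta/4)$ so that Lemma \ref{lem:sard} holds with $\eta=\eta_{m-1}$ and $\eta'=\eta_m$. For $m>M$ put $\eta_m=\eta_M$.

All families of balls below are ordered so that the scales do not increase, and each center is $\frac1{100}$-conical at the scale of its ball. Let $\sigma$ be a nonempty finite subfamily. Denote by $r_\sigma$ its smallest scale, by $\sigma^+$ the set of its members of that scale, and by $b_0$ the first member of $\sigma^+$. Put $\sigma^-=\sigma\setminus\sigma^+$ and $U_\sigma=\bigcap_{b\in\sigma^+}\bar B_{3r_\sigma}(x_b)$. We associate to $\sigma$ two lists of functions:
\[
\mathcal S(\sigma)=(f_a)_{a\in\sigma},\qquad\mathcal P(\sigma)=\bigl((f_a)_{a\in\sigma^-},\ (f_b-f_{b_0})_{b\in\sigma^+\setminus\{b_0\}}\bigr).
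\]
The list $\mathcal S(\varnothing)$ is empty.

\begin{definition}
A family of balls is in \emph{general position} if for every nonempty finite subfamily $\sigma$, for $\mathcal F=\mathcal S(\sigma)$ and for $\mathcal F=\mathcal P(\sigma)$,
\begin{equation}\label{eq:GP}
y\in U_\sigma\ \text{ and }\ |f(y)|\le\eta_{|\sigma|}r_\sigma\ \text{ for all }f\in\mathcal F\quad\Longrightarrow\quad\Gram_y\mathcal F\ge\eta_{|\sigma|}.
\end{equation}
\end{definition}

Note that $|\dist_{x_a}-\rho_a|\le|f_a|$. So for $\mathcal F=\mathcal S(\sigma)$, the condition $y\in U_\sigma$ follows from the other one.

\begin{lemma}\label{lem:insert}
For every compact $Q\subseteq X$ there is $\eps>0$ with the following property. Let $\mathcal B$ be a finite family in general position, and let $c$ be a further ball with $x_c\in Q$ whose scale $r$ does not exceed those in $\mathcal B$. Suppose that $c$ and its neighbors in $\mathcal B$ form an $\eps$-configuration, in which the centers of scale $r$ are at mutual distances at least $r$. Then
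\begin{enumerate}
\item\label{insert:count} $c$ has at most $n+1$ neighbors of larger scale in $\mathcal B$;
\item\label{insert:radius} $\rho_c\in[r,2r]$ can be chosen so that $\mathcal B$, followed by $c$, is in general position.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\delta$ in Corollary \ref{cor:model} so small that the following holds for every list of at most $M$ functions of the form $f_a$ or $f_a-f_b$: their values divided by $r$, and their Gram determinant, differ from the Euclidean counterparts by at most $\eta_M/2$. Take the corresponding $\eps$, and require also $\eps\le\eta_M/20$.

Suppose that $\sigma$ consists of $n+2$ neighbors of larger scale. For $a\in\sigma$ we have $|f_a(x_c)|\le20r\le\eta_Mr_\sigma$, so $\Gram_{x_c}\mathcal S(\sigma)\ge\eta_M$ by \eqref{eq:GP}. But the Gram determinant of $n+2$ vectors in $\R^{n+1}$ is zero. This contradicts Corollary \ref{cor:model} applied to $\sigma\cup\{c\}$, and proves item \ref{insert:count}. In particular the whole configuration has at most $M$ members.

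Write $f_c=f_c^0-\omega r$, where $f_c^0$ corresponds to the radius $r$ and $\omega\in[0,3]$ is to be chosen. Apply Corollary \ref{cor:model} to the configuration with $\omega=0$. The pairings \eqref{eq:pairing} do not depend on $\omega$.

We must verify \eqref{eq:GP} for $\sigma=\sigma'\cup\{c\}$ with $\sigma'\subseteq\mathcal B$. If its hypothesis holds at some point, then all members of $\sigma$ are neighbors of $c$. So at most $2^{M+1}$ lists matter. Put $m=|\sigma|$. If $\sigma^+=\{c\}$, then $\mathcal P(\sigma)=\mathcal S(\sigma')$, and \eqref{eq:GP} for this list is already known. Every other list has the form $\mathcal F=(\mathcal F',g-\omega r)$, where
\[
\mathcal F'=\mathcal S(\sigma'),\ \ g=f_c^0,\qquad\text{or}\qquad\mathcal F'=\mathcal P(\sigma'),\ \ g=f_c^0-f_{b_0}.
\]
In the second case $r_{\sigma'}=r$ and $U_\sigma\subseteq U_{\sigma'}$.

Suppose that \eqref{eq:GP} fails for $\mathcal F$ at a point $y$. In both cases $\Gram_y\mathcal F'\ge\eta_{m-1}$, because $\mathcal B$ is in general position. So $\hat y$ satisfies the conditions of Lemma \ref{lem:sard} for the Euclidean counterparts of $\mathcal F'$ and $g$, with $\eta=\eta_{m-1}$ and $\eta'=\eta_m$. Moreover $|\hat g(\hat y)-\omega|\le2\eta_m\le\beta/2$. Hence each list excludes only values of $\omega$ lying in two intervals of length $2\beta$. The total excluded length is at most $2^{M+1}\cdot4\beta=1$, so a suitable $\omega\in[0,3]$ exists.
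\end{proof}

Let $\mathcal C$ be a configuration at $c$. For $a\in\mathcal C$ put
\begin{equation}\label{eq:h}
h_a=\begin{cases}f_c&\text{if }a=c,\\ f_c-f_a&\text{if }a\ne c\text{ and }r_a=r_c,\\ -f_a&\text{if }r_a>r_c.\end{cases}
\end{equation}
For $c\in\sigma\subseteq\mathcal C$ define
\[
Z(\sigma)=\{h_a=0\text{ for all }a\in\sigma\setminus\{c\}\},\qquad W(\sigma)=Z(\sigma)\cap\{h_a\le0\text{ for all }a\in\mathcal C\}.
\]
Let $\partial W(\sigma)$ be the subset of $W(\sigma)$ where $h_a=0$ for $a=c$ or for some $a\in\mathcal C\setminus\sigma$.

\begin{lemma}\label{lem:face}
For every compact $Q\subseteq X$ there is $\eps>0$ with the following property. Let $\mathcal C$ be an $\eps$-configuration at $c$ in general position, with $x_c\in Q$ and at most $M$ members. If $W(\sigma)\ne\varnothing$, then $W(\sigma)$ is an AR, its topological boundary in $Z(\sigma)$ is $\partial W(\sigma)$, and
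\[
\Sph^{d-1}*\partial W(\sigma)\simeq\Sigma_{x_c}X,\qquad d=|\sigma|-1.
\]
\end{lemma}

\begin{proof}
Take counterexamples with $\eps_i\to0$ and apply Lemma \ref{lem:config}. We may assume that $\sigma$ and the ordering do not depend on $i$. The sequences $h_a/r_i$ are admissible, and their limits $\hat h_a$ are affine for $a\ne c$. So Proposition \ref{prop:cell} gives a contradiction, once we verify its hypothesis on the gradients.

Let $w$ be a point of the limit set $W$, and let $\tau$ consist of $c$ and all $a$ with $\hat h_a(w)=0$. Put $\mathcal F=\mathcal S(\tau)$ if $\hat h_c(w)=0$, and $\mathcal F=\mathcal P(\tau)$ otherwise. The list of those $h_a$ with $\hat h_a(w)=0$ is obtained from $\mathcal F$ by a fixed invertible linear transformation. Let $y_i\to w$. Since $\hat f_b(w)=\hat f_c(w)\le0$ for $b\in\tau^+$, we have $y_i\in U_\tau$ for large $i$. Also $f(y_i)=o(r_i)$ for all $f\in\mathcal F$. Thus $\Gram_{y_i}\mathcal F\ge\eta_M$ by \eqref{eq:GP}. By item \ref{config:gram} of Lemma \ref{lem:config}, the limit gradients are independent at $w$.
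\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}

\begin{proof}
Let $\alpha$ be the given open cover. Exhaust $X$ by compact sets $Q_1\subseteq Q_2\subseteq\cdots$, each contained in the interior of the next, and let $m(x)$ be the least $m$ with $x\in Q_m$. Choose $\frac1{100}\ge\eps_1\ge\eps_2\ge\cdots$ so that $\eps_m$ works for $Q_m$ in Lemma \ref{lem:insert}, Lemma \ref{lem:face} and item \ref{model:count} of Corollary \ref{cor:model}. Put $s_0=1$ and $s_j=\eps_js_{j-1}$.

{\bf Step 1:} We construct the balls.

Call $x$ \emph{eligible in generation $j$} if $x\in Q_j$, the point $x$ is $\eps_{m(x)+1}$-conical at scale $s_j$, and $\bar B_{10s_j}(x)$ lies in $Q_{m(x)+1}$ and in a member of $\alpha$. Every point is eligible in all sufficiently late generations.

Suppose that the generations before $j$ have been chosen, and put
\[
K_{j-1}=\{f_a\ge0\text{ for all balls }a\text{ of generations }1,\dots,j-1\},\qquad K_0=X.
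\]
Among the points of $K_{j-1}$ eligible in generation $j$, take a maximal set with mutual distances at least $s_j$. It is finite, and possibly empty. These are the centers of generation $j$, and their scale is $s_j$. Order them, and choose their radii one at a time by Lemma \ref{lem:insert}.

To see that the lemma applies, let $c$ be one of these balls and $m=m(x_c)\le j$. If $a$ is a neighbor of $c$, then $x_c\in\bar B_{10r_a}(x_a)\subseteq Q_{m(x_a)+1}$. So $m(x_a)+1\ge m$, and $x_a$ is $\eps_m$-conical at scale $r_a$. If $r_a>r_c$, then $r_c/r_a\le\eps_j\le\eps_m$. Hence the neighbors of $c$ form an $\eps_m$-configuration.

The resulting family is in general position. For each ball $c$, the set $\mathcal C(c)$ of all its neighbors, including those chosen after it, is an $\eps_{m(x_c)}$-configuration for the same reason. It has at most $13^n+n+1=M$ members, by Corollary \ref{cor:model} and Lemma \ref{lem:insert}.

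By maximality, an eligible point of $K_{j-1}$ is at distance less than $s_j$ from a center of generation $j$, so it does not lie in $K_j$. Thus the decreasing closed sets $K_j$ have empty intersection. Every compact set is therefore disjoint from $K_j$ for large $j$.

{\bf Step 2:} We define the cells.

For a ball $c$ of generation $j$, put
\[
V_c=K_{j-1}\cap\{f_c\le0\}\cap\{f_c\le f_b\text{ for all }b\text{ of generation }j\}.
\]
This compact set lies in a member of $\alpha$. A point of $K_{j-1}\setminus K_j$ belongs to $V_c$ for any $c$ of generation $j$ that minimizes $f_c$ there. Hence
\begin{equation}\label{eq:later}
K_j=\bigcup\{V_e: e\text{ has generation greater than }j\}\qquad\text{for all }j\ge0.
\end{equation}
In particular the cells cover $X$, and the cover is locally finite by the end of Step 1. Let $N$ be its nerve; empty cells contribute no vertex. Directly from the definition,
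\begin{equation}\label{eq:older}
V_a\cap K_j=\{f_a=0\}\cap K_j\qquad\text{if $a$ has generation at most }j.
\end{equation}

{\bf Step 3:} We identify the intersections of cells and their faces.

Let $\sigma$ be a $d$-simplex of $N$ and $V_\sigma=\bigcap_{a\in\sigma}V_a$. Choose $c\in\sigma^+$ and let $j$ be its generation. Define $h_a$ by \eqref{eq:h} for all $a$ of generation at most $j$. Then $V_c$ is the set where all $h_a\le0$. By the definition of the cells and \eqref{eq:older},
\begin{equation}\label{eq:faces}
V_c\cap V_a=V_c\cap\{h_a=0\}\quad\text{for such }a\ne c,\qquad V_c\cap K_j=V_c\cap\{h_c=0\}.
\end{equation}

If such a ball $a$ is not a neighbor of $c$, then $f_a>0$ on $\{f_c\le0\}$, and hence $h_a<0$ there. For $a$ of generation $j$ this follows from $\dist(x_a,x_c)>6s_j$. For older $a$ it follows from $\dist(x_a,x_c)-\rho_a>4s_j$, where the sign is determined by $x_c\in K_{j-1}$. So $\sigma\subseteq\mathcal C(c)$, and in particular $\dim N<M$. For the configuration $\mathcal C(c)$, equations \eqref{eq:later} and \eqref{eq:faces} now give
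\begin{equation}\label{eq:intrinsic}
V_\sigma=W(\sigma),\qquad\bigcup_{e\notin\sigma}V_\sigma\cap V_e=\partial W(\sigma).
\end{equation}

By Lemma \ref{lem:face}, $V_\sigma$ is an AR, which is item \ref{main2:AR}. For $\sigma=\{c\}$ we have $Z(\sigma)=X$, so the same lemma and \eqref{eq:intrinsic} give item \ref{main2:bd}. Finally, the nonempty sets $V_\sigma\cap V_e$ with $e\notin\sigma$ form a finite cover of $\partial W(\sigma)$. Its nerve is $\Lk(\sigma)$, and its nonempty intersections are ARs by item \ref{main2:AR}. Lemma \ref{lem:nerve} and Lemma \ref{lem:face} yield
\[
\Sph^{d-1}*\Lk(\sigma)\simeq\Sph^{d-1}*\partial W(\sigma)\simeq\Sigma_{x_c}X,
\]
which is item \ref{main2:link}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main1}}

\begin{proof}
A locally finite simplicial complex of finite dimension admits a $\CAT(1)$ metric by \cite{Ber83}, see also \cite[Chapter II.5]{BH99}. Smooth manifolds are triangulable. So it remains to show that an $n$-manifold $X$ with curvature bounded above is triangulable, and smoothable if $n=4$.

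We may assume that $X$ is connected. Manifolds of dimension at most $3$ are triangulable \cite{Moi77}, and connected noncompact $4$-manifolds are smoothable \cite{Qui82}. So we may assume that $n\ge5$, or that $n=4$ and $X$ is closed.

Let $\alpha$ be the cover given by Theorem \ref{thm:alpha}, and apply Theorem \ref{thm:main2} to it. By Theorem \ref{thm:LN}, every $d$-simplex $\sigma$ of the nerve $N$ satisfies
\[
\Sph^{d-1}*\Lk(\sigma)\simeq\Sph^{n-1}.
\]
The left side is the $d$-fold suspension of $\Lk(\sigma)$, so $\Lk(\sigma)$ has the homology of $\Sph^{n-d-1}$. Taking $d=0$ shows that the vertex links are simply connected. By Theorem \ref{thm:edwards}, $N$ is an $n$-manifold, and it is smoothable if $n=4$. Lemma \ref{lem:nerve} provides an $\alpha$-equivalence $N\to X$. Hence $X$ is homeomorphic to $N$ by Theorem \ref{thm:alpha}.
\end{proof}

\section{Applications}\label{sec:app}

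In this section we turn the known obstructions to triangulation into obstructions to upper curvature bounds. We begin with dimension $4$.

\begin{corollary}\label{cor:four}
Let $X$ be a closed oriented $4$-manifold with curvature bounded above, for instance a locally $\CAT(0)$ one. Then
\begin{enumerate}
\item the Kirby--Siebenmann invariant of $X$ vanishes;
\item if $X$ is spin, its signature is divisible by $16$;
\item if the intersection form of $X$ is definite, it is diagonalizable over $\mathbb Z$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main1}, $X$ is smoothable, which gives the first item. The other two are then the theorems of Rokhlin and of Donaldson \cite{Don87}.
\end{proof}

\begin{corollary}
In every dimension $n\ge4$ there is a closed manifold that admits no metric with curvature bounded above.
\end{corollary}

\begin{proof}
For $n=4$, Freedman's $E_8$-manifold \cite{Fre82} is spin and has signature $8$. For $n\ge5$, apply Theorem \ref{thm:main1} to the closed non-triangulable manifolds of \cite{Man16}.
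\end{proof}

Davis, Fowler and Lafont \cite{DFL14} constructed, for each $n\ge6$, a closed aspherical $n$-manifold with word hyperbolic fundamental group that cannot be triangulated. Theorem \ref{thm:main1} therefore gives the following.

\begin{corollary}\label{cor:asph}
For every $n\ge6$ there is a closed aspherical $n$-manifold with word hyperbolic fundamental group that admits no locally $\CAT(\kappa)$ metric for any $\kappa\in\R$.
\end{corollary}

\begin{remark}
This does not answer Gromov's question, since these groups might act geometrically on $\CAT(0)$ spaces other than the universal covers of the manifolds.
\end{remark}

We close with a problem that our argument does not settle. A homology manifold with curvature bounded above is a manifold outside a locally finite set \cite{LN22}, and Theorem \ref{thm:main2} applies to it. However, Theorem \ref{thm:alpha} is not available at the exceptional points.

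\begin{conjecture}
Every GCBA space that is a homology manifold is homeomorphic to a simplicial complex.
\end{conjecture}

\end{document}
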